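# Regular reflection of a plane shock by a three-dimensional cone

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global self-similar solutions for the regular reflection of a plane shock by a circular cone in three-dimensional potential flow. The result is non-perturbative and holds in an explicit range of data for every adiabatic exponent $\gamma\ge7$. For a fixed density ratio and large $\gamma$, it covers every cone with a subsonic reflection point, down to the detachment angle. We also prove that some restriction is necessary. For every $\gamma>1$ and every sufficiently weak incident shock, there is an interval of angles for which a wedge has a subsonic regular reflection and a cone has none.

## 1. Problem and results

### The problem

Potential flow is governed by
$$\rho_t+\operatorname{div}(\rho\nabla\Phi)=0,\qquad \Phi_t+\tfrac12|\nabla\Phi|^2+h(\rho)=0,\qquad h=\frac{c^2-1}{\gamma-1},\quad c^2=\rho^{\gamma-1}.$$
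We use the frame in which the gas behind the incident shock is at rest, with $\rho=c=1$. Write $\Phi=t\psi(\xi)$, where $\xi=(x,x')\in\mathbb R\times\mathbb R^2$ is position divided by time. Axisymmetric objects are described in the meridian half-plane $(x,y)$, $y=|x'|$. Put $e=(1,0)$.

The cone is $\{x\le U-y\cot\theta\}$, with vertex $O=Ue$ and half-angle $\theta<\pi/2$. The incident shock is $\{x=-\sigma\}$. Behind it $\psi=0$. Ahead of it, in $x<-\sigma$, the gas moves with the cone, $\psi=U(x+\sigma)$, and the density is $\rho_0\in(0,1)$. The jump conditions give
$$\sigma=\rho_0(U+\sigma),\qquad (U+\sigma)^2=\frac{2(1-\rho_0^{\gamma-1})}{(\gamma-1)(1-\rho_0^2)}.$$
In particular $U+\sigma\le1$ if $\gamma\ge3$. The incident shock meets the cone in the circle $\mathcal P$ generated by $P=(-\sigma,(U+\sigma)\tan\theta)$. Set
$$N=(\sin\theta,\cos\theta),\qquad T=(-\cos\theta,\sin\theta),\qquad m=U\sin\theta .$$

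The self-similar equation is
$$A:D^2\psi=0,\qquad A=c^2I-V\otimes V,\qquad V=D\psi-\xi, \tag{1.1}$$
where $c^2=1+(\gamma-1)(\xi\cdot D\psi-\psi-\frac12|D\psi|^2)$. The slip condition on the cone is $\psi_N=m$.

On a compressive shock whose normal $\nu$ points into the gas at rest,
$$\psi=0,\qquad D\psi=q(s)\nu,\qquad s=\xi\cdot\nu>1 . \tag{1.2}$$
The increasing function $q$ is determined by
$$a:=s-q=s/\rho,\qquad s^2-a^2=2h(\rho),\qquad \rho>1. \tag{1.3}$$
We put $q=0$ for $s\le1$.

Let $\nu_\omega=(\cos\omega,\sin\omega)$ and $F(\omega)=q(P\cdot\nu_\omega)\,\nu_\omega\cdot N$. A reflected shock at $P$ must satisfy $F(\omega)=m$. The least root $\omega_P\in(0,\pi)$ gives von Neumann's *weak state* $p=q(P\cdot\nu_{\omega_P})\nu_{\omega_P}$.

Call $\theta$ a *subsonic angle* if this root exists, $F'(\omega_P)>0$, and $|p-P|$ is less than the sound speed of this state. The first two conditions say that $\theta$ exceeds the detachment angle [2, Ch. 7]. All three conditions are the same for a cone and a wedge.

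**Definition.** A *subsonic reflection* is an axisymmetric pair $(\Omega,\psi)$ with these properties.

- $\Omega$ is the bounded region of gas between the part $W$ of the cone surface from $O$ to $\mathcal P$ and a closed $C^1$ disc $\Gamma$. The disc meets the cone exactly in its boundary $\mathcal P$.
- $\psi\in C^1(\overline\Omega)$. Away from $O$ and $\mathcal P$, both $\Gamma$ and $\psi$ are smooth up to the boundary.
- (1.1) holds in $\Omega$, $\psi_N=m$ on $W$, and (1.2) holds on $\Gamma$ with the outer normal.
- $|V|<c$ on $\overline\Omega$.

Extend such a $\psi$ by the two constant states. If $\Omega\subset\{x>-\sigma\}$, as it will be, this gives a global Lipschitz weak solution of the reflection problem, and the density increases across both shocks.

### Previous results

For wedges, Chen and Feldman [1] proved existence for angles near $\pi/2$, and Elling [6] treated another range of data. Chen and Feldman [2] then reached the detachment angle when $U\le1$. In particular, when $U\le 1$ a wedge has a subsonic reflection at every subsonic angle. For convexity and uniqueness see Chen, Feldman and Xiang [3]. Recent work on non-uniform states [4] is also two-dimensional.

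In three dimensions there are results on steady conical shocks, such as [5], and on shock interactions for the Chaplygin gas [13]. With the cone reflection problem as the intended application, Schrecker [12] proved linear $C^{1,\alpha}$ estimates at the vertex for axisymmetric solutions. See [15] for recent regularity theory on cones. To my knowledge, no existence or nonexistence theorem for the nonlinear cone reflection problem was known.

### New results

**Theorem 1 (existence).** Let $\gamma\ge7$, and let $\theta$ be a subsonic angle with
$$\sigma\le\tfrac15,\qquad (U+\sigma)\tan\theta\ge3.3+3\sigma . \tag{1.4}$$
Then a subsonic reflection exists. For some $\alpha>0$, $\psi\in C^{1,\alpha}(\overline\Omega)$ and $\Gamma$ is a $C^{1,\alpha}$ graph $x=f(y)$. Moreover $D\psi(P)=p$, $\psi_x>0$ and $\psi_y\ge0$.

**Corollary 2.**

(a) For every $\gamma\ge7$, Theorem 1 applies on a nonempty open set of $(\rho_0,\theta)$.

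(b) For every $\rho_0\in(0,1)$ and all $\gamma\ge\gamma_0(\rho_0)$, a subsonic reflection exists at every subsonic angle.

**Theorem 3 (nonexistence).** Let $\gamma>1$, and let $\rho_0$ be sufficiently close to $1$. There is a nonempty open interval of subsonic angles at which no subsonic reflection exists.

Theorem 3 assumes neither monotonicity nor $D\psi(P)=p$. It shows that the direct analogue of the Chen–Feldman theorem is false for cones.

The value $\gamma=7$ is the usual Tait exponent for water. I do not prove existence for air, or for supersonic reflection points. The restrictions in Theorem 1 are used only in Section 4. The continuation principle, Proposition 3.1, holds for all $\gamma>1$.

### Method and quoted results

Directional monotonicity and degree theory are used as in [2]. The interior ellipticity principle is due to Elling and Liu [7], and starting from a reflection with a flat shock is an idea of Elling [6].

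The new difficulty is that azimuthal curvature destroys the ellipticity principle on the shock. This failure yields Theorem 3. For Theorem 1 we overcome it with global geometric bounds on the shock.

Besides maximum principles and Schauder theory [8], we use three results.

- **(A)** Consider a smooth uniformly elliptic equation $a(\xi,u,Du):D^2u=0$, possibly with a smooth, uniformly oblique, nonlinear condition on a smooth boundary portion. A $C^1$ bound on a classical solution gives local $C^{1,\alpha}$ bounds, and hence local bounds on all derivatives [8, Ch. 13; 10; 11].
- **(B)** Consider a linear uniformly elliptic equation with smooth coefficients and no zeroth-order term, in a bounded piecewise smooth domain. Prescribe zero Dirichlet data on some faces. On the other, mutually disjoint, faces prescribe $k\cdot Dv+k_0v$, with $k$ strictly outward and $k_0\ge0$. Suppose the faces meet transversally. Then Hölder data ($C^{\alpha}$ inside, $C^{1,\alpha}$ on the boundary) give a continuous solution that is classical away from the edges [9].
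- **(C)** Smooth Fredholm maps are locally proper, and locally their regular values are open and dense [14].

## 2. Local relations

Let $H$ be the $2\times2$ meridian Hessian of $\psi$, and let $g=\psi_y/y$. Then (1.1) reads
$$A:H+c^2g=0. \tag{2.1}$$
On $W$ we have $V\parallel T$, and
$$\psi_{TN}=0,\qquad (1-|V|^2/c^2)\psi_{TT}+\psi_{NN}+g=0. \tag{2.2}$$

On a shock put $\nu=\nu_\omega$, $\tau=(-\sin\omega,\cos\omega)$, $b=-\xi\cdot\tau$ and $B^2=c^2-a^2>0$. Thus $V=-a\nu+b\tau$, and the state is subsonic exactly when $|b|<B$. Differentiating (1.3) gives
$$q'=\frac{q(c^2+as)}{sB^2},\qquad q'B^2-aq=\frac{qc^2}{s},\qquad aq'+q=\frac{qc^2(a+s)}{sB^2}. \tag{2.3}$$
If $\kappa=\partial_\tau\omega$ is the meridian curvature, differentiating (1.2) gives
$$H\tau=\kappa(q\tau-q'b\nu). \tag{2.4}$$

Write $s(\cdot)$ for the inverse of $q$. The gradient condition in (1.2) is $G(\xi,D\psi)=0$, where
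$$G(\xi,z)=|z|\,s(|z|)-\xi\cdot z.$$
On the shock, $G_z=(q/q')\nu+b\tau$.

At a root of $F=m$ we have $V\cdot P<0<P\cdot T$. Hence $V=-|V|T$, $N=(-b\nu-a\tau)/|V|$ and $b<0$. It follows that
$$\frac{p\cdot T}{m}=\frac a{|b|},\qquad F'=\frac{q'b^2-aq}{|V|},\qquad G_z\cdot T=-\frac{F'}{q'},\qquad G_z\cdot N>0. \tag{2.5}$$

### Sonic states

Let $(R,\varphi)$ be polar coordinates in the meridian plane, so that $b=R\sin(\omega-\varphi)$. A shock state is sonic exactly when
$$R^2=s^2+B^2=1+(\gamma+1)h.$$
This determines the sonic value of $s$ as a function of $R>1$:
$$\frac1{s^2}=\int_0^1\big(1+\mu(R^2-1)u\big)^{-1/\mu}du,\qquad \mu=\frac{\gamma-1}{\gamma+1}. \tag{2.6}$$
Define $\beta(R)\in(0,\pi/2)$ by $\cos\beta=s/R$. A shock state is subsonic exactly when $|\omega-\varphi|<\beta(R)$. Since $\xi\cdot\nu>0$, a subsonic shock is a polar graph with
$$\Big|\frac{d\log R}{d\varphi}\Big|<\tan\beta(R). \tag{2.7}$$

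Put $\lambda=2/(\gamma+1)$ and $Q=(|V|^2-c^2)/(\gamma+1)$. Then
$$DQ=(D^2\psi-\lambda I)V,\qquad\text{and on the shock}\quad Q_\tau=b\big((aq'+q)\kappa-\lambda\big). \tag{2.8}$$
Set $\kappa_*=\lambda/(aq'+q)$. At a sonic state, (2.1) becomes
$$b^2\psi_{\nu\nu}+2ab\psi_{\nu\tau}+a^2\psi_{\tau\tau}+c^2g=0.$$
Eliminating $\psi_{\nu\nu}$ and using (2.3) and (2.4), we obtain the key identity
$$b\,(b\nu+a\tau)\cdot HV=c^2\Big(ag-\frac{\kappa qc^2}{s}\Big)=ac^2\Big(g-\frac{\kappa}{\kappa_*}Kq\Big),\qquad K=\frac{B^2}{a(R^2-1)}. \tag{2.9}$$
Here $g/q=\sin\omega/y$ is the azimuthal curvature of the shock. This term is absent for a wedge.

### Locating subsonic angles

Let $m_s(R)$ be the value of $qB/c$ at the sonic state. It tends to $0$ as $R\to1$ and to $\infty$ as $R\to\infty$.

At $P$, the sonic vector $V$ with $b<0$ makes the angle $\arcsin(m_s/|P|)$ with $-P$. The vector $-T$ makes the angle $\arcsin(m/|P|)$ with $-P$, on the same side. So at the sonic direction, $F-m=V\cdot N$ has the sign of $m_s-m$. By (2.3) and (2.5), $F'>0$ at every root that is not subsonic. Consequently:

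> **(S)** If $m=m_s(|P|)$ at some angle, the weak state there is sonic and is a simple root. All nearby angles with $m>m_s(|P|)$ are subsonic angles.

## 3. A deformation and maximum principles

In Sections 3, 5 and 6, $\gamma>1$ is arbitrary, and $\theta_*$ is a subsonic angle with $U\le1$ and $\omega_P<\pi/2$.

Rotate $P$, $p$ and the wall line rigidly clockwise about the origin, keeping the symmetry axis fixed. This gives a family of problems indexed by
$$\theta\in[\theta_*,\theta_1],\qquad \theta_1=\theta_*+\omega_P(\theta_*)<\pi.$$
The numbers $m$, $|P|$ and $|p|$ stay fixed, while $U=m/\sin\theta$ and $\omega_P=\theta_1-\theta$. We still have $F<m$ on $[0,\omega_P)$. Write $P=(x_P,y_P)$.

For $\theta>\pi/2$ the wall is a funnel. At $\theta_1$ we have $O=p$, and there is the explicit subsonic reflection
$$\psi=|p|(x-x_P),\qquad \Gamma\subset\{x=x_P\}. \tag{3.1}$$

Call a subsonic reflection *admissible* if $\psi_x>0$ on $\overline\Omega$ and $D\psi(P)=p$. Then $\Gamma$ is a graph $x=f(y)$ and $\psi\le0$. Call it *monotone* if also $\psi_y\ge0$. Let $\mathcal S$ be the set of all monotone solutions with $\theta\in[\theta_*,\theta_1]$.

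**Proposition 3.1.** Suppose that $Q\le-\delta<0$ on $\Gamma$, uniformly over $\mathcal S$. Then $\mathcal S$ contains a $C^{1,\alpha}$ solution with $\theta=\theta_*$.

The proof occupies the rest of this section and Sections 5 and 6.

Differentiating (1.1) shows that every Cartesian derivative of $\psi$ is annihilated by
$$L=A:D^2+\big(2V-2D^2\psi\,V-(\gamma-1)\Delta\psi\,V\big)\cdot D .$$
Hence $L\psi_x=0$ and $L\psi_y=c^2\psi_y/y^2$.

For any fixed $P'\in\mathbb R^3$, the function $\ell=\psi+(P'-\xi)\cdot D\psi$ satisfies $D\ell=D^2\psi\,(P'-\xi)$. Therefore $L\ell=0$ as well.

Let $\omega=\arctan(\psi_y/\psi_x)$ throughout $\overline\Omega$.

**Lemma 3.2.** For an admissible solution:

(i) $\omega\le\omega_P$.

(ii) A negative minimum of $\omega$ can occur only at a point of $W$ where $\psi_T\le0$.

(iii) If $\theta\ge\pi/2$, a negative minimum of $\psi_y$ can occur only on $\Gamma$.

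*Proof.* Let $k$ be a maximum of $\tan\omega$ exceeding $\tan\omega_P$, or a negative minimum. It is not attained on the axis or at $P$. The function $Z=\psi_y-k\psi_x$ satisfies
$$(L-c^2/y^2)Z=kc^2\psi_x/y^2,$$
which excludes an interior extremum.

At an extremum on $\Gamma$ we have $\kappa=0$. Then (2.4) gives $Z_\nu=0$, contrary to Hopf's lemma.

At an extremum on $W$ we have $\psi_{TT}=0$. Then (2.2) gives $\omega_N=g\psi_T/|D\psi|^2$. At the maximum both $g$ and $\psi_T$ are positive, which is impossible. At the minimum $g<0$, so $\psi_T\le0$.

For (iii), the equation for $\psi_y$ excludes interior points. At a negative minimum on $W$, $\psi_{TT}=0$ and $\partial_N\psi_y=-g\cos\theta\le0$. This contradicts Hopf's lemma. ∎

**Lemma 3.3.** Suppose $\xi_0\in\Gamma\setminus\mathcal P$ has a normal $\nu$ with $\nu_y\ge0$, and that $\xi_0$ maximizes $\xi\cdot\nu$ on $\Gamma$. Let $k$ be a meridian vector with $k\cdot\nu>0$. If the Cartesian derivative $\partial_k\psi$ is nonconstant, it does not attain its maximum at $\xi_0$.

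*Proof.* We have $\kappa\ge0$ and $g\ge0$. At a maximum, Hopf's lemma gives $\tau\cdot Hk=0$ and $k\cdot Hk>0$. Also $\tau\cdot H\tau=q\kappa\ge0$. Thus $H$ is nonnegative and nonzero, contradicting (2.1). ∎

**Lemma 3.4.** An admissible solution that is sufficiently close in $C^1$ to a monotone one, at a nearby angle, is monotone.

*Proof.* We first show that if $\theta\le\pi/2$, every admissible solution satisfies
$$\psi_x\le U\ \text{ in }\overline\Omega,\qquad \psi_x<U\ \text{ on }\Gamma\setminus\mathcal P. \tag{3.2}$$
Here $\omega_P>0$, by (2.5). The function $\psi_x$ is nonconstant, since otherwise (2.1) gives $\psi_y\psi_{yy}\le0$ and hence $\psi_y\equiv0$. Its maximum is at least $\psi_x(O)=U$.

Suppose the maximum is attained at $\xi_0\in\Gamma\setminus\mathcal P$, with normal $\nu$ and speed $s$.

If $\nu_y<0$, then $x(\xi_0)>s$. At a point of $\Gamma$ with maximal $x$, the normal is $e$ and the speed exceeds $s$. So $\psi_x$ is larger there, which is impossible.

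If $\nu_y\ge0$, maximize $\xi\cdot\nu$ over $\Gamma$. By Lemma 3.3 the maximum exceeds $s$. A maximizer other than $P$ would have the same normal and a larger $\psi_x$. Therefore $P\cdot\nu>s$. But then $D\psi\cdot N<F(\omega)\le m$ at $\xi_0$, so $\psi_x<U$, again a contradiction.

A maximum greater than $U$ cannot occur at $O$ or $P$. At any other point of $W$ it would force $\theta<\pi/2$, $g<0$ and $\psi_{TT}=0$. Then $\partial_N\psi_x=-g\sin\theta>0$, which is impossible. This proves (3.2).

For $\theta<\pi/2$, (3.2) and the slip condition give $\psi_y\ge0$ on $W$. By Lemma 3.2(ii), every admissible solution is then monotone.

If the given monotone solution has $\theta>\pi/2$, then $\psi_T\ge-m\cot\theta>0$ on $W$. Positivity persists nearby, and Lemma 3.2(ii) applies again.

It remains to consider a monotone solution at $\pi/2$ and a nearby solution with $\theta\ge\pi/2$. By (3.2), and since $\psi_y(P)>0$, there is $k_0>0$ such that the nearby solution satisfies
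$$\psi_x>k_0\ \text{ on }W,\qquad \psi_x<k_0\ \text{ on }\Gamma\cap\{\psi_y\le0\}.$$
Suppose $k=\min\tan\omega<0$. Lemma 3.2(ii) gives $\min\psi_y<kk_0$, while Lemma 3.2(iii) gives $\min\psi_y>kk_0$. ∎

The next lemma replaces convexity of the shock.

**Lemma 3.5.** Every monotone solution satisfies
$$s\ge P\cdot\nu\ \text{ on }\Gamma,\qquad |D\psi|\le\max(U,|p|)\ \text{ in }\overline\Omega .$$

*Proof.* We show that $\psi+(P-\xi)\cdot D\psi\le0$. If not, there is $k>0$ such that, with $d=P-ke-\xi$, the function $\ell=\psi+d\cdot D\psi$ has maximum zero. Since $\psi_y\ge0$, the maximum is attained in the meridian half-plane containing $P$.

We have $\ell(P)<0$. Also $\ell(O)<0$, because $\psi_T\ge O\cdot T$ on $W$. Since $L\ell=0$, the maximum lies at a smooth boundary point.

- On $\Gamma$, $\ell=0$ makes $d$ a nonzero multiple of $\tau$. Then $\ell_\tau=0$ gives $\kappa=0$, so $\ell_\nu=0$. This contradicts Hopf's lemma.
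- On $W$, Hopf's lemma gives $\psi_{NN}\,d\cdot N<0$, where $d\cdot N=-k\sin\theta$. Thus $\psi_{NN}>0$, and $\psi_{TT}<0$ by (2.2). Now $0=\ell_T=\psi_{TT}\,d\cdot T$ gives $d\cdot T=0$. Hence $\ell_{TT}=-\psi_{TT}>0$, a contradiction.

Restricting the inequality to $\Gamma$ proves the first claim.

On $W$ we have $O\cdot T\le\psi_T\le p\cdot T$, which gives the second claim there. A larger maximum of $|D\psi|$ would be the maximum of a nonconstant Cartesian derivative. It would therefore occur at some $\xi_0\in\Gamma\setminus\mathcal P$, in the direction $\nu=\nu(\xi_0)$.

The speed $s$ is then maximal at $\xi_0$, and $P\cdot\nu\le s$. So $\xi_0$ maximizes $\xi\cdot\nu$ on $\Gamma$, contradicting Lemma 3.3. ∎

**Lemma 3.6.** For an admissible solution, $Q$ attains its maximum on $\Gamma$ or at $O$. Moreover $Q(O)\le-1/(\gamma+1)$.

*Proof.* By (2.2) and (2.8), $Q_N=0$ on $W$. So at a maximum in $\Omega$ or on the smooth part of $W$, we have $DQ=0$ and $D^2Q\le0$. With $S=D^2\psi$, differentiating (1.1) and (2.8) gives
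$$A:D^2Q=\operatorname{tr}(AS^2)+(\gamma-1)c^2(\Delta\psi)^2+2|SV|^2-2V\cdot SV+\lambda\operatorname{tr}A .$$
Since $SV=\lambda V$, this is at least $3\lambda(c^2-|V|^2)>0$, a contradiction. At $O$ we have $V=0$ and $c\ge1$. ∎

## 4. The shock stays subsonic

We now deduce Theorem 1 from Proposition 3.1. Let $y_*$ and $\varphi_*$ be the height and polar angle of $P$ at $\theta_*$. By (1.4),
$$\varphi_*-\pi/2\le\sigma/y_*<0.052 .$$

**Bounds for $\beta$.** By (2.6), $\beta(R)$ increases with $\gamma$. Comparing with $\mu=\frac12$ and $\mu=1$, and writing $l=\log R$, we get
$$\frac{R^2-1}{R^2+1}\le\tan^2\beta\le l+l\coth l-1\le l+\frac{l^2}3. \tag{4.1}$$
The lower bound is equivalent to each of $B^2\ge s^2-1$, $\;B^2\ge(R^2-1)/2$, and $2\beta\ge\arccos R^{-2}$.

For $\gamma=7$ and $z=\rho^2$,
$$R^2=\frac{4z^3-1}3,\qquad \tan^2\beta=\frac{3z^2}{z^2+z+1}-\frac1z.$$
Both increase with $z$. Taking $z=7/4$ and $z=15/8$ gives, for all $\gamma\ge7$,
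$$\tan\beta>1\quad(R\ge2.62),\qquad \tan\beta>1.055\quad(R\ge2.92). \tag{4.2}$$

**The state at $P$.** We have $a\ge1$, since $\gamma\ge3$. Subsonicity gives $s^2+B^2>|P|^2\ge3.3^2$, so $B^2>4$. From $F'>0$ and (2.3),
$$b^2>\frac{asB^2}{c^2+as}\ge\Big(\frac1{as}+\frac2{B^2}\Big)^{-1}>\frac23>\sigma^2 .$$
Therefore $\omega_P(\theta_*)<\pi/2$, and the setting of Section 3 applies. It also follows that the shock speed at $P$ is at most $y_*$.

Next, $|b|<y_*$ gives $\cot\theta_*\le1/y_*\le a/|b|$. By (2.5), $U\le|p|$ throughout the deformation. Lemma 3.5 now yields, for all solutions in $\mathcal S$,
$$s\le y_*\quad\text{on }\Gamma. \tag{4.3}$$

**Location of the shock.** Define
$$\Theta(R)=\int_0^{\log R}\frac{dl}{\sqrt{l+l^2/3}}=2\sqrt3\,\operatorname{arsinh}\sqrt{\tfrac13\log R}.$$
Direct evaluation gives
$$\Theta(1.26)<0.95,\quad \Theta(2.62)<1.88,\quad \Theta(2.92)<1.97,\quad \Theta(3.3)>2.061,$$
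and $\Theta'>1/6$ on $[3.3,3.9]$. Thus (1.4) implies $\Theta(|P|)-\varphi_*>0.49$.

By (2.7) and (4.1), $\Theta(R)-\varphi$ decreases along $\Gamma$ towards $P$. Hence
$$\varphi\le\min\{\Theta(R)-0.49,\ \varphi_*\}\quad\text{on }\Gamma. \tag{4.4}$$
In particular $R\ge1.26$ where $\varphi\ge0.46$. Since $f$ is nonincreasing, $x\ge1.26\cos0.46$ on the rest of $\Gamma$. Therefore
$$R\ge9/8\quad\text{on }\Gamma. \tag{4.5}$$

We also claim that (4.4) implies
$$\varphi<2\beta(R). \tag{4.6}$$

- For $R\le2.62$, the function $\Theta(R)-\arccos R^{-2}$ is increasing, because $2(e^{4l}-1)^{-1/2}\le(l+l^2/3)^{-1/2}$. At $2.62$ it is less than $1.88-1.42<0.49$.
- For $2.62\le R\le2.92$, we have $\varphi<1.48<\pi/2<2\beta$.
- For $R\ge2.92$, we have $2\beta>\pi/2+0.053>\varphi_*$.

**Exclusion of sonic points.** Suppose $\max_\Gamma Q\to0$ along a sequence in $\mathcal S$. The maximum points eventually differ from $P$, since $Q(P)<0$ is fixed. Pass to a subsequence along which the cone angles, the maximum points and their normals converge. By (4.5), the limit is a sonic state with $b=\pm B\ne0$.

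*Case $b<0$.* Here $\varphi=\omega+\beta$ with $\omega\ge0$, so $y>0$. At the maximum points $Q_\tau=0$ and $Q_\nu\ge0$. Thus $\kappa=\kappa_*$, and the Hessians converge by (2.1) and (2.4). In the limit, (2.8) and (2.9) give
$$0\le b^2Q_\nu=ac^2q\Big(\frac{\sin\omega}y-K\Big).$$
But (4.6) gives $\omega<\beta$, so $y=s\sin\omega+B\cos\omega>2s\sin\omega$. Also $K\ge1/(2a)>1/(2s)$, by (4.1). This is a contradiction.

*Case $b>0$.* At the maximum points, $R$ increases as one moves along $\Gamma$ towards the axis. The maximum of $R$ on the arc from such a point to the axis is attained where $b=0$, that is, where $R=s$. By (4.3), the limit point has $R\le y_*$.

In the limit $\beta\le\varphi+\beta=\omega\le\omega_P$. Lemma 3.5 gives $R\cos\beta\ge P\cdot\nu\ge|P|\cos(\varphi_*-\beta)$. Equivalently,
$$R\ge y_*\tan\beta-\sigma. \tag{4.7}$$
For $9/8\le R\le2.92$, (4.1) gives $\tan\beta>R/3.3>1/3$. By (1.4), the right side of (4.7) then exceeds $R$. For $R\ge2.92$, it exceeds $(1.055-0.052)y_*>R$. Both are contradictions.

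Thus the hypothesis of Proposition 3.1 holds, and Theorem 1 follows from that proposition.

## 5. Uniform regularity

Assume the hypothesis of Proposition 3.1. All constants in this section are uniform over $\mathcal S$, and $\delta>0$ may decrease from line to line. Let $r$ be the distance to $\{O\}\cup\mathcal P$.

### Basic estimates

By Lemma 3.5, $D\psi$ and $f(0)$ are bounded. Hence so are $\Omega$ and $\psi$. By Lemma 3.6, $A$ is uniformly elliptic.

On $\Gamma$ we have $B^2\ge\delta$, so $s\ge1+\delta$. Since $0\le\omega\le\omega_P(\theta_*)<\pi/2$, it follows that $\psi_x\ge\delta$ on $\partial\Omega$, and therefore in $\Omega$.

We next separate the shock from the wall. If $\theta\le\pi/2+\varepsilon$ with $\varepsilon$ small, then $f(0)\ge1+\delta\ge U+\delta/2$. For larger $\theta$, we have $f(0)\ge x_P\ge U+\delta$.

The inequality $s\ge P\cdot\nu$ says that $(f(y)-x_P)/(y_P-y)$ is nondecreasing. Thus
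$$f(y)-(U-y\cot\theta)\ge\delta(y_P-y). \tag{5.1}$$

Near $\Gamma$, use $(\psi,x')$ as independent variables and $x$ as the unknown. The shock becomes flat, and the equation remains uniformly elliptic. The boundary condition becomes $\partial x/\partial\psi=1/(q\nu_x)$. Its right side is a smooth function of $(x',x,D_{x'}x)$, so the condition is oblique.

By (5.1), we may apply (A) on balls of radius $\delta r$. This gives
$$|D^k\psi|\le C_kr^{1-k}\qquad(k\ge1). \tag{5.2}$$

### Continuity at the vertex

We claim that $V\to0$ at $O$, uniformly over $\mathcal S$. Let $M$ be the largest limit of $|V|$ along sequences of solutions and points tending to the vertex. Rescale $\psi-|\xi|^2/2$ about $O$, with Lipschitz scaling, along a sequence realizing $M$.

By (5.2), a subsequence converges to an axisymmetric steady subsonic flow outside an infinite cone. Its velocity satisfies $V\cdot N=0$ and $|V|\le M$, with equality at a point other than the vertex. For this flow, with $S=DV$,
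$$A:D^2\tfrac12|V|^2=\operatorname{tr}(AS^2)+(\gamma-1)c^2(\operatorname{tr}S)^2+2|SV|^2,\qquad \partial_N|V|^2=0 .$$
The strong maximum principle and Hopf's lemma make $|V|$ constant. Hence $S=0$. A constant axial vector tangent to the cone is zero, so $M=0$.

### A linear estimate

Let $C^{k,\alpha}_\eta$ consist of axisymmetric functions whose rescaled $C^{k,\alpha}$ norms on balls of radius $\delta r$ are $O(r^\eta)$. Let $\zeta$ be an axisymmetric cutoff, equal to $1$ near $O$ and supported in a small ball. Put
$$\mathcal X=C^{2,\alpha}_{1+\alpha}(\Omega)\oplus\mathbb R\zeta,\qquad \mathcal Y=C^{0,\alpha}_{\alpha-1}(\Omega)\times C^{1,\alpha}_\alpha(W)\times C^{1,\alpha}_\alpha(\Gamma),$$
and $\mathcal L_0v=(A:D^2v,\ v_N,\ G_z\cdot Dv)$.

**Lemma 5.1.** Let $\alpha>0$ be small. Suppose $v$ is bounded, axisymmetric, locally $C^{2,\alpha}$ where $r>0$, and tends to zero at $\mathcal P$. Then
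$$\|v\|_{\mathcal X}\le C\big(\|\mathcal L_0v\|_{\mathcal Y}+\sup|v|\big).$$

The vertex part is a version of the Neumann case of [12] that also covers funnels.

*Proof.* Put $M=\|\mathcal L_0v\|_{\mathcal Y}$. By Schauder estimates, it suffices to prove decay of order $r^{1+\alpha}$ for $v-v(O)$ at $O$ and for $v$ at $\mathcal P$.

*At $O$.* We know that $A/c^2\to I$. Use $r^\alpha(Cr+x-U)$ as a barrier for the data, and the supersolution $r^{-1/2}$ to remove the vertex. This gives
$$\sup_{\Omega\cap B_r}(\pm v)\le\sup_{\Omega\cap\partial B_r}(\pm v)+CMr^{1+\alpha}. \tag{5.3}$$

Every nonzero axisymmetric Neumann eigenvalue of a spherical cap exceeds $2$. Indeed, differentiate the eigenfunction along a rotation that moves the axis. The result has the same eigenvalue, has mean zero, and vanishes on the boundary. Its extension by zero is a test function for the eigenvalue $2$ of $S^2$, but is not an eigenfunction on $S^2$.

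So a bounded axisymmetric harmonic function with zero Neumann data on the cone equals a constant plus $O(r^{1+\alpha_1})$. Here $\alpha_1>0$ is uniform in $\theta$.

Fix $\alpha<\alpha'<\alpha_1$ and a small $\eta>0$. For small $r$,
$$\operatorname{osc}_{B_{\eta r}}v\le\eta^{1+\alpha'}\operatorname{osc}_{B_r}v+CMr^{1+\alpha}.$$
Otherwise, rescale a sequence of counterexamples and normalize by the oscillation. By (5.3), the limit is a harmonic function that violates the preceding decay. Iterating the inequality gives the claim at $O$.

*At $\mathcal P$.* Stretch the $T$ direction so that the meridian part of $A(P)$ is scalar. Use polar coordinates $(\varrho,\chi)$ at $P$, with the wall at $\chi=0$ and the tangent to $\Gamma$ at $\chi=\chi_0$.

By (2.5) and $G_z\cdot\nu>0$, the vector $G_z$ has an angle $\chi_1\in(\chi_0,\pi/2)$. Take $\alpha$ with $\alpha\chi_0+\chi_1<\pi/2$, and set
$$w=\varrho^{1+\alpha}\cos\big((1+\alpha+\varepsilon)\chi+\varepsilon\big).$$
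For small $\varepsilon>0$, near $P$ we have
$$w\ge\delta r^{1+\alpha},\quad A:D^2w\le-\delta r^{\alpha-1},\quad w_N\le-\delta r^\alpha,\quad G_z\cdot Dw\ge\delta r^\alpha.$$
The last inequality comes from $\cos(\alpha\chi_0+\chi_1)>0$. Comparison with $w$ finishes the proof. ∎

The local argument at $O$, applied to $\psi-Ux$, gives near $O$
$$|D^k\psi|\le Cr^{1+\alpha_0-k}\qquad(2\le k\le4) \tag{5.4}$$
for some uniform $\alpha_0>0$.

### The reflection circle

We prove (5.4) near $\mathcal P$ by Morrey's Dirichlet growth method. In the meridian plane, define
$$E(t)=\int_{\Omega\cap\{y>y_P-t\}}|H|^2,\qquad I(t)=\int_{\Omega\cap\{y=y_P-t\}}|H| .$$
By (5.2), $I\le C$. Since $g$ is bounded here, (2.1) gives $|H|^2\le-C\det H+C$. Also
$$2\int\det H=\oint(D\psi-p)\wedge dD\psi .$$
The wall contributes zero to the boundary integral.

We have $m-F(\omega)\ge\delta(\omega_P-\omega)$ on $[0,\omega_P]$. At the shock end of the cross-section,
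$$F(\omega)=\psi_N+O(t)=m+O(I+t).$$
So $|\omega-\omega_P|\le C(I+t)$ there, and $|D\psi-p|\le C(I+t)$ on the whole cross-section. The cross-section therefore contributes $O(I^2+t)$.

On $\Gamma$ we have $D\psi=q(\xi\cdot\nu_\omega)\nu_\omega$. Extend $q$ smoothly below $s=1$ for this step. The boundary form is then $j(\xi,\omega)\,d\omega+O(1)\,d\xi$, with $j$ smooth and $j(P,\omega_P)=0$. It differs from the differential of $\int_{\omega_P}^\omega j(\xi,\omega')\,d\omega'$ by $O(1)\,d\xi$. So $\Gamma$ also contributes $O(I^2+t)$.

No term arises at $P$, because $I$ is bounded and $D\psi\to p$. We conclude that
$$E(t)\le C(I^2+t)\le C\big(tE'(t)+t\big).$$
The first inequality bounds $E$. The second then gives $E(t)\le Ct^\varepsilon$ for some $\varepsilon>0$. Interpolation with (5.2) at each scale yields (5.4), after decreasing $\alpha_0$.

## 6. Proof of Proposition 3.1

Fix a small $\alpha<\alpha_0$.

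**A fixed domain.** Choose a smooth family of smooth reference shocks $x=f_\theta(y)$, lying beyond the wall and equal to $\{p\cdot(\xi-P)=0\}$ near $P$. Choose a smooth family of axisymmetric functions $\psi_\theta$, equal to $Ux$ near $O$ and to $p\cdot(\xi-P)$ near $P$.

Take the support of $\zeta$ small enough to miss the reference shocks and all shocks in $\mathcal S$. Smooth the function $U-y\cot\theta$ near $y=0$, changing its graph only inside $\{\zeta=1\}$, and call the result $w_\theta$. Put $\chi=(1-\zeta)(x-w_\theta)$.

For a radial function $u\in C^{2,\alpha}_\alpha(\{|x'|<y_P\})$, with weight the distance to the rim, let $\Lambda_u$ be the flow of $\chi\partial_x$ for time $u(y)$. This map fixes the wall and a neighbourhood of $O$. Every solution in $\mathcal S$ is represented on the reference domain by
$$u=\log\frac{f-w_\theta}{f_\theta-w_\theta},\qquad v=(\psi-\psi_\theta)\circ\Lambda_u\in\mathcal X .$$
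Identify the reference domains by a smooth family of axisymmetric diffeomorphisms, homogeneous of degree one near the vertices. Define
$$\mathcal F(\theta,u,v)=\big(A:D^2\psi,\ \psi_N-m,\ G(\xi,D\psi),\ \psi|_\Gamma\big)\circ\Lambda_u .$$
Near $\mathcal S$, this is a smooth map into $\mathcal Y\times C^{2,\alpha}_{1+\alpha}(\Gamma)$. Indeed, it is built from products and smooth functions of $u$, $v$ and their derivatives, and the boundary expressions vanish at $O$ and $\mathcal P$.

By Section 5, $\mathcal S$ is compact. Zeros of $\mathcal F$ near $\mathcal S$ are smooth away from $O$ and $\mathcal P$, and they are admissible. By Lemma 3.4 they belong to $\mathcal S$.

**The linearization.** At a solution, use the unknown
$$\dot\psi=\dot v-\chi\,\dot u\,\partial_x(\psi-\psi_\theta).$$
By (5.2), this is a bounded and invertible change of variables.

The last component of the derivative is $\dot\psi+\chi\psi_x\dot u$, which determines $\dot u$. Eliminating $\dot u$ leaves an operator $\mathcal L:\mathcal X\to\mathcal Y$. It differs from $\mathcal L_0$ by lower-order terms, which are compact by (5.4).

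By Lemma 5.1, $\mathcal L$ has closed range and finite-dimensional kernel. Its index is therefore locally constant on $\mathcal S$.

**The endpoint $\theta_1$.** Here Lemma 3.2 gives $\psi_y\equiv0$. So (3.1) is the only solution in $\mathcal S$ at this angle. At this solution,
$$\mathcal Lv=(A:D^2v,\ v_N,\ G_z\cdot Dv+v).$$
The maximum principle, Hopf's lemma and (5.3) show that $\mathcal L$ is injective. Hence $\|v\|_{\mathcal X}\le C\|\mathcal Lv\|_{\mathcal Y}$.

To prove surjectivity, first take data vanishing near $O$ and $\mathcal P$. By (B), solve on $\Omega\cap\{|\xi-O|>\varepsilon,\ y<y_P-\varepsilon\}$, with zero values on the two new faces.

The strict supersolution $C-|\xi-O|^2-x$ bounds these solutions uniformly in $\varepsilon$. The barrier $w$ of Lemma 5.1 makes them $O(r^{1+\alpha})$ at $\mathcal P$. By that lemma, a limit as $\varepsilon\to0$ lies in $\mathcal X$.

General data are handled by cutting off and passing to a local limit, using the uniform estimate. Thus $\mathcal L$ is invertible at (3.1).

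**Degree.** Let $\mathcal S_0$ be the part of $\mathcal S$ where the index is zero. It is compact, it is isolated among the zeros of $\mathcal F$, and it contains (3.1). By (C), it has a neighbourhood on whose closure $\mathcal F$ is proper and Fredholm, with no other zeros.

Take a small value that is regular for $\mathcal F$ and for its restrictions to $\theta=\theta_*$ and $\theta=\theta_1$. Its preimage is a compact one-dimensional manifold whose boundary lies over $\theta_*$ and $\theta_1$. There is exactly one boundary point over $\theta_1$, so there is at least one over $\theta_*$.

Letting the regular value tend to zero gives a solution in $\mathcal S$ at $\theta_*$. This proves Proposition 3.1 and Theorem 1. ∎

## 7. Proof of Corollary 2

(a) Let $\rho_0\to0$ with $y_P=3.3+3\sigma$. In the limit, $|P|=3.3$ and $U^2=2/(\gamma-1)$, so $\sin^2\theta>0.97$. At the sonic state with $R=3.3$,
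$$\frac{m_s^2}{U^2}=(1-c^{-2})\,B^2\,\frac{\rho-1}{\rho+1}.$$
Here $c^2=1+9.89\mu$. Both $c$ and $B$ increase with $\gamma$, while $\rho$ decreases. Using (2.6), the right side is at most

- $0.888\cdot6.2\cdot0.176<0.97$ for $7\le\gamma\le9$;
- $0.909\cdot6.75\cdot0.136<0.97$ for $\gamma\ge9$.

Thus $m>m_s(|P|)$ for small $\rho_0$. Increase $\theta$ until equality first holds. By (S), slightly smaller angles are subsonic, and they satisfy (1.4) strictly. These conditions are open.

(b) Fix $\rho_0$ and let $\gamma\to\infty$. Then $U$ and $\sigma$ are of order $\gamma^{-1/2}$. At any subsonic angle $|P|>1$, so $|p|\ge m\ge U/2$ for large $\gamma$.

Suppose $|P|\le4$, and put $z=(\gamma-1)\log\rho$ at the weak state. Then $16\ge s^2\ge(e^z-1)/z$, so $z$ is bounded. Hence $|p|\le s\log\rho=O(1/\gamma)$, a contradiction. So $|P|>4$, and (1.4) holds. ∎

## 8. Proof of Theorem 3

Let $\theta_s$ be the least angle with $|P|>1$ and $m\le m_s(|P|)$. Equality holds there. By (S), all slightly smaller angles are subsonic.

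As $\rho_0\to1$ we have $m\le U\to0$, so $R=|P|\to1$ at $\theta_s$. By (2.6), $K\to1/2$. Since $\varphi>\pi/2$ at $P$,
$$\frac{\sin\omega_P}{y_P}=\frac{s-B\cot\varphi}{R^2}\ge\frac s{R^2}\to1 .$$
Therefore, for $\rho_0$ near $1$,
$$g_0:=p_y/y_P>Kq\qquad\text{at }\theta_s. \tag{8.1}$$
We show that (8.1) excludes subsonic reflections for all $\theta$ near $\theta_s$. Suppose instead that they exist along a sequence $\theta\to\theta_s$.

**Step 1: a global comparison.** In the meridian plane let $\psi_2=p\cdot(\xi-P)$. We claim that $\psi_2\le\psi\le0$. The upper bound follows from the maximum principle, since $\psi_N>0$ on $W$ and $\psi_x(O)>0$.

Suppose $Z=\psi_2-\psi$ has a positive maximum. We exclude each possible location.

- It is not at $P$, where $Z=0$.
- It is not on the axis, since $Z_y>0$ there and $Z_T(O)>0$.
- It is not in the interior, since $A:D^2Z=c^2p_y/y>0$.
- It is not on $W$, by Hopf's lemma, since $Z_N=0$.
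- On $\Gamma$ we would have $p=(q+k)\nu$ with $k\ge0$, so $G(\xi,p)\ge0$. But $G(\xi,p)=-\psi_2=-Z<0$.

This proves the claim.

Use the coordinates $X=-(\xi-P)\cdot T$ and $Y=(\xi-P)\cdot N$. Then $\psi_2=m(Y-kX)$ with $k=p\cdot T/m$, and $\Omega\subset\{0\le Y\le kX\}$.

**Step 2: the curvature forced at $P$.** By (2.5), $G_z(P,p)=(G_1,G_2)$ has positive components in these coordinates. At $\theta_s$, define
$$H_0=\operatorname{diag}(d_0,-g_0),\qquad G_1d_0=G_2g_0k .$$
Then $G_z\cdot H_0\tau=0$, so $H_0$ satisfies (2.4) for some number $\kappa_0$.

The matrix $H_0$ also satisfies (2.1) at the sonic state, with $g=g_0$, and $V$ is an eigenvector of $H_0$. So the left side of (2.9) vanishes. By (8.1),
$$\kappa_0>\kappa_*. \tag{8.2}$$

**Step 3: a barrier.** Take $0<\varepsilon\ll\varepsilon'\ll1$. On $0\le X\le X_1$, set
$$\Psi=\tfrac12(d_0-\varepsilon')X^2-\tfrac12(g_0-\varepsilon)Y^2+\varepsilon XY-C_0X^3/X_1 .$$
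Choose $C_0$, independent of $X_1$, so that $\Psi\le0$ at $X=X_1$ in the sector. Then $|D^2\Psi|\le C$ and $|D\Psi|\le CX$, uniformly in $X_1$.

We claim that, for a fixed small $X_1$ and all $\theta$ near $\theta_s$,
$$\psi\ge\psi_2+\Psi\qquad\text{in }\overline\Omega\cap\{X\le X_1\}. \tag{8.3}$$
Consider a positive maximum of $Z=\psi_2+\Psi-\psi$. By Step 1, it has $0<X<X_1$. It is not on $W$, where $Z_N=\varepsilon X>0$.

At an interior maximum, $D\psi=p+O(X_1)$ and $\psi=O(X_1)$. Hence $A$ is close to its sonic value, whose meridian part is $c^2N\otimes N$. It follows that
$$A:D^2Z=c^2\varepsilon+o(1)>0$$
as $X_1\to0$ and $\theta\to\theta_s$. This is impossible.

At a maximum on $\Gamma$, we have $G(\xi,p+D\Psi)\ge0$, as in Step 1. Also $0\le-\psi_2<\Psi$, so $Y=kX+O(X^2)$. Therefore
$$G(\xi,p+D\Psi)=G_z(P,p)\cdot D\Psi+O(X^2)\le X\big(-G_1\varepsilon'+C\varepsilon+o(1)\big)<0 .$$
This contradiction proves (8.3).

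**Step 4: the contradiction.** Let $\Sigma$ be the curve that starts at $P$, runs towards smaller $\varphi$, and solves $d\log R/d\varphi=\tan\beta(R)$. By (2.7), $\Gamma$ lies outside $\Sigma$. So an initial arc of $\Sigma$, of length independent of $\theta$, lies in $\overline\Omega$. On this arc, (8.3) gives $\psi_2+\Psi\le0$.

Let $\theta\to\theta_s$. The limiting curve is tangent to $\{\psi_2=0\}$ at $P$. Its shock states have $Q\equiv0$, so by (2.8) its curvature at $P$ is $\kappa_*$. Expanding in arclength $l$ gives
$$0\ge\psi_2+\Psi=\tfrac12q\big(\kappa_0-\kappa_*+O(\varepsilon')\big)l^2+o(l^2).$$
For small $\varepsilon'$ this contradicts (8.2). ∎
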